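# A Torelli theorem for noncommutative K3 surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the derived Torelli theorem for every noncommutative K3 surface which belongs to a complete polarized family. In particular, the Kuznetsov components of Gushel–Mukai fourfolds, Gushel–Mukai sixfolds and cubic fourfolds are classified by their Mukai Hodge structures, both within each class and across the classes. The theorem holds in a strong form: a Hodge isometry which matches the central charges of two stability conditions comes from exactly one equivalence which matches the stability conditions themselves. The proof adapts the combination of versality and automatic split-generation by which Sheridan and Smith proved homological mirror symmetry for generalized Greene–Plesser mirrors.

## 1 Introduction

### 1.1 Derived Torelli theorems

Mukai and Orlov showed that the derived category of a projective K3 surface is determined by the Hodge structure on its Mukai lattice [Muk87, Orl97]. Huybrechts and Stellari extended this to twisted K3 surfaces [HS05, HS06]. In both cases the Hodge isometries induced by equivalences are exactly the orientation-preserving ones [HMS09, Rei19].

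There are categories with the same homological behaviour which do not come from a surface. Kuznetsov found one inside the derived category of each cubic fourfold [Kuz10], and Kuznetsov and Perry found one for each Gushel–Mukai (GM) variety of dimension four or six [KP18]. These categories still have Mukai Hodge structures [AT14, Per22], and Huybrechts asked whether they are determined by them.

Several cases are known. Huybrechts treated non-special cubic fourfolds and very general members of each Hassett divisor [Huy17]. If there is a non-zero isotropic algebraic class, the results of [BLMNPS21, PPZ22] reduce the question to twisted K3 surfaces. Recently Guo and Zhang answered it for all pairs of cubic fourfolds [GZ26]. They realize the Fano variety of lines of one cubic as a fine moduli space for both categories, and compare the resulting comonads. For GM varieties there are explicit equivalences between period partners and duals [KP23], and between certain GM fourfolds containing a plane and certain cubics [KP18]. To our knowledge the general question has remained open, both for two GM varieties and for a GM variety and a cubic.

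In this paper we answer the question for a class of categories containing all of these. We define the class in §1.2, formulate the question in §1.3, and state our results in §1.4. Examples follow in §1.5, and an outline of the proof in §1.6.

### 1.2 Categorical data

We work over $\mathbb C$. All functors are dg functors, equivalently Fourier–Mukai functors. A morphism of functors means a morphism in the derived category of kernels.

A *noncommutative K3 surface* is an admissible subcategory $A$ of the derived category of a smooth projective variety, with Serre functor $[2]$ and with the Hochschild homology of a K3 surface. Thus $HH^i(A)\cong HH_{2-i}(A)$ vanishes for $i<0$ and $i=1$, and is $\mathbb C$ for $i=0$.

Topological K-theory, with the negative of the Euler form, gives the *Mukai lattice* $\widetilde H(A)$. It carries a functorial weight-two Hodge structure whose pieces are $HH_2$, $HH_0$ and $HH_{-2}$ [Per22]. As part of the definition, we require that $\widetilde H(A)$ be even and unimodular of signature $(4,20)$, and that $H^{2,0}\oplus H^{0,2}$ be the complexification of a positive plane. We write $N(A)$ for the lattice of integral $(1,1)$-classes, and call $A$ *isotropic* if $N(A)$ contains a non-zero isotropic vector.

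Let $\mathcal P(A)\subset N(A)_{\mathbb C}$ consist of the vectors whose real and imaginary parts span a positive plane. Let $\mathcal P_0(A)$ consist of those orthogonal to no $(-2)$-class of $N(A)$. We write $\mathrm{Stab}(A)$ for the space of Bridgeland stability conditions, with respect to $N(A)$, whose central charge is $Z=(\Omega,-)$ with $\Omega\in\mathcal P_0(A)$. The map $\eta:\sigma\mapsto\Omega$ is a covering of a union of components of $\mathcal P_0(A)$, by the argument of [Bri08, §8].

**Definition 1.1.** A *polarized family* over a smooth connected quasi-projective variety $S$ consists of:

- an $S$-linear admissible subcategory $\mathcal A\subset D^b(\mathcal X)$, for some smooth projective $\mathcal X\to S$, which is 2-Calabi–Yau over $S$ and whose closed fibres are noncommutative K3 surfaces;
- a constant positive definite sublattice $T\subset N(\mathcal A_s)$ of rank two;
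- a stability condition on $\mathcal A$ over $S$ with respect to $T^\vee$, in the sense of [BLMNPS21], whose central charge is given by a vector $\Omega_T\in T_{\mathbb C}$ lying in $\mathcal P_0(\mathcal A_s)$ for all $s$.

The stability condition singles out components $\mathrm{Stab}^\dagger(\mathcal A_s)$, $\mathcal P^+(\mathcal A_s)$ and $\mathcal P_0^+(\mathcal A_s)$.

**Definition 1.2.** We say that the *period condition* holds if the local period maps from $S$ to the 20-dimensional period domain of $T^\perp$ are submersions.

**Definition 1.3.** We say that the *Mukai condition* holds if the following is true for every $s$, every primitive $v\in N(\mathcal A_s)$ with $v^2\ge0$, and every $v$-generic $\sigma\in\mathrm{Stab}^\dagger(\mathcal A_s)$. The moduli space $M_\sigma(v)$ is a non-empty smooth projective variety of dimension $v^2+2$, deformation equivalent to a Hilbert scheme of points on a K3 surface. If $v^2>0$, the Mukai homomorphism $\theta:v^\perp\to H^2(M_\sigma(v),\mathbb Z)$ is a Hodge isometry.

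We call a polarized family *complete* if both conditions hold. A *complete noncommutative K3 surface* is one which has been identified with a fibre of such a family.

#### 1.2.1 Running example: cubic fourfolds

For a smooth cubic fourfold $X$, let $\mathrm{Ku}(X)=\langle\mathcal O,\mathcal O(1),\mathcal O(2)\rangle^\perp$. Here $T=A_2$, and $T^\perp$ is the primitive cohomology of $X$ up to sign and Tate twist [AT14]. So the period condition is the infinitesimal Torelli theorem for cubics. Stability conditions were constructed in [BLMS23], and over an étale neighbourhood of any point of the space of smooth cubics in [BLMNPS21]. The Mukai condition is [BLMNPS21, Theorem 29.2]. Hence $\mathrm{Ku}(X)$ is complete.

#### 1.2.2 Running example: Gushel–Mukai varieties

Let $X$ be a smooth GM variety of dimension four or six, and $\mathrm{Ku}(X)$ its Kuznetsov component [KP18]. Using the duality theorem of [KP23], it is shown in [PPZ22, §4] that $\mathrm{Ku}(X)$ is equivalent to the Kuznetsov component of an ordinary GM fourfold with smooth canonical quadric.

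For these fourfolds $T=A_1^{\oplus2}$, and $T^\perp$ is the vanishing cohomology up to sign and Tate twist [Pert19]. The period condition is proved in [DIM15]. Stability conditions are constructed, fibrewise and in families, in [PPZ22, §§4–5], and the Mukai condition is [PPZ22, Theorem 1.5]. Hence $\mathrm{Ku}(X)$ is complete.

### 1.3 Statement of the derived Torelli problem

A Hodge isometry $\varphi:\widetilde H(A)\to\widetilde H(A')$ *preserves orientation* if it takes $\mathcal P^+(A)$ to $\mathcal P^+(A')$. Huybrechts' question (see [Huy17] and [MS19, §3]) then reads:

**Question A.** *Are two noncommutative K3 surfaces equivalent if and only if there is an orientation-preserving Hodge isometry between their Mukai lattices?*

### 1.4 Main results

Our main result is a strong Torelli theorem, in which stability conditions play the role of Kähler classes.

**Theorem B.** *Let $A$ and $A'$ be complete noncommutative K3 surfaces, and let $\sigma\in\mathrm{Stab}^\dagger(A)$ and $\sigma'\in\mathrm{Stab}^\dagger(A')$. Let $\varphi:\widetilde H(A)\to\widetilde H(A')$ be a Hodge isometry with $\varphi(\eta(\sigma))=\eta(\sigma')$. Then there is an equivalence $P:A\to A'$, unique up to isomorphism, such that $P_*=\varphi$ and $P\sigma=\sigma'$.*

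The two categories may belong to different families, and $\varphi$ need not respect the lattices $T$.

**Theorem C.** *Question A has a positive answer for complete noncommutative K3 surfaces. More precisely, a Hodge isometry between their Mukai lattices is induced by an equivalence if and only if it preserves orientation.*

**Corollary D.** *Let each of $X$ and $X'$ be a smooth cubic fourfold, GM fourfold or GM sixfold. Then $\mathrm{Ku}(X)\simeq\mathrm{Ku}(X')$ if and only if their Mukai lattices are Hodge isometric.*

Let $\mathrm{Aut}^\dagger(A)$ be the group of autoequivalences preserving $\mathrm{Stab}^\dagger(A)$, and $O^+(A)$ the group of orientation-preserving Hodge isometries. The following extends [Bri08, Theorem 1.1].

**Corollary E.** *If $A$ is complete, then $\eta:\mathrm{Stab}^\dagger(A)\to\mathcal P_0^+(A)$ is a Galois covering, and there is an exact sequence*
$$1\to\mathrm{Deck}(\eta)\to\mathrm{Aut}^\dagger(A)\to O^+(A)\to1 .$$
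*The stabilizer of $\sigma$ maps isomorphically to the group of Hodge isometries fixing $\eta(\sigma)$.*

**Remark 1.4.** When $X$ and $X'$ are both cubics, Corollary D is the theorem of Guo and Zhang [GZ26]. We do not use their result.

**Remark 1.5.** We do not answer Question A without the completeness hypothesis. For example, our results will apply to the K3 categories of Debarre–Voisin varieties only once these are shown to form a complete family.

### 1.5 Examples

#### 1.5.1 Cubic fourfolds and Gushel–Mukai fourfolds

For odd $a\ge3$, consider the lattice
$$N_a=\begin{pmatrix}2&-1&0\\-1&2&a\\0&a&2\end{pmatrix}.$$
It contains both $A_2$ and $A_1^{\oplus 2}$. A Mukai Hodge structure with algebraic part $N_a$ therefore gives a point of the period domain for cubics and a point of the period domain for GM fourfolds, of discriminant $2a^2-6=12,44,92,\dots$

Whenever these points are the periods of varieties $X$ and $X'$, Corollary D gives $\mathrm{Ku}(X)\simeq\mathrm{Ku}(X')$. This equivalence cannot pass through a twisted K3 surface. Indeed, half the quadratic form is
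$$(x-y/2)^2+(z+ay/2)^2-(a^2-3)y^2/4,$$
which is anisotropic because $a^2-3\equiv6 \pmod 8$.

#### 1.5.2 Categories without spherical classes

Suppose that $A$ is complete and that $N(A)$ has no $(-2)$-class. Then $\mathcal P_0^+(A)=\mathcal P^+(A)$ has fundamental group $\mathbb Z$, and a generator acts on $\mathrm{Stab}^\dagger(A)$ as $[2]$. So $\mathrm{Aut}^\dagger(A)$ is a central extension of $O^+(A)$ by the group of even shifts.

### 1.6 Outline

Sheridan and Smith [SS21], building on [Sei15, She20], compare two Calabi–Yau categories in four steps. They identify small subcategories at a special point of moduli, extend the identification over a family by versality, and specialize it to the point of interest. They then show that the small subcategories split-generate, using the automatic criterion of [PS15, Gan16]. One of their examples is $\mathrm{Ku}(X)$ for a cubic fourfold. We follow the same four steps, with both categories algebraic.

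Our special points are the isotropic ones, where the categories are twisted K3 surfaces (§2.4). If $A$ is not isotropic, we deform $A$ and $A'$ together over a base $B$ of dimension at least 18, with the original categories over $0\in B$. A versality argument spreads the equivalences out from the special points (§4.2); kernels were deformed in this way in [HMS09, AT14, Huy17]. The special points meet every curve through $0$, so we obtain an equivalence over a punctured neighbourhood of $0$ (§4.3).

The main difficulty is the specialization to $0$, because a limit of invertible kernels need not be invertible. We therefore specialize only the small subcategories. Ours consist of the objects parametrized by a few compact moduli spaces. Their morphisms lie in degrees $0$, $1$ and $2$, however large the moduli spaces are. This range is much shorter than $\dim B$, so the identification of morphisms and compositions extends across $0$ by Hartogs' theorem (§4.4).

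Finally we use automatic split-generation. A compact moduli space detects the Calabi–Yau class in Hochschild homology, and this splits off the diagonal as in Abouzaid's criterion [Abo10]. The splitting is strong enough that no higher compositions have to be matched (§3).

For moduli of sheaves on a K3 surface, the splitting and the recovery of the category from a comonad are due to Markman and Mehrotra [MM15]. That method is also used in [GZ26]. Our contributions are the specialization argument and the control of stability conditions in §2.3 and §3.3.

## 2 Stability conditions

We will often move $\sigma$ and $\sigma'$. Suppose that $\sigma_t$ and $\sigma'_t$ are paths with $\varphi(\eta(\sigma_t))=\eta(\sigma'_t)$, and that $P_*=\varphi$. By uniqueness of path lifting, $P\sigma_0=\sigma'_0$ if and only if $P\sigma_1=\sigma'_1$. So such a move does not affect the truth of Theorem B.

For $\Omega\in\mathcal P(A)$, let $\Pi$ be the plane spanned by its real and imaginary parts. We decompose $u\in N(A)_{\mathbb R}$ as $u_++u_-$, with $u_+\in\Pi$ and $u_-\perp\Pi$, and put $|u_\pm|=\sqrt{\pm u_\pm^2}$. We say that $\Omega$ is *normalized* if $Z:\Pi\to\mathbb C$ is an isometry. This can be arranged using the action of $GL_2^+(\mathbb R)$.

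### 2.1 Results about families

We use the following facts. In (a)–(c), $\mathcal A$ is the pullback of a polarized family to a smooth quasi-projective variety $B$. It is equipped with some stability condition over $B$, with respect to a lattice on which we fix a Euclidean norm.

(a) Suppose that $\|u\|\le C|Z(u)|$ for the classes $u$ of all semistable objects. Then any path of central charges starting at $Z$, and staying in the open ball of radius $1/C$ about $Z$, lifts uniquely to a path of stability conditions over $B$ [BLMNPS21, Theorem 22.2].

(b) Stability is an open condition. The stack of semistable objects of given class and phase is of finite type and universally closed over $B$. If all its objects are stable, it is a $\mathbb G_m$-gerbe over an algebraic space proper over $B$ [BLMNPS21, Theorem 21.24].

(c) If $v$ is a flat section of $\widetilde H(\mathcal A_b)$ which is everywhere of type $(1,1)$, then the stack of simple objects of class $v$ without negative self-extensions is smooth over $B$ [Per22, Theorem 1.4].

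(d) Let $M_\sigma(v)$ be as in Definition 1.3, with $v^2>0$. There is a generator $w$ of $\Pi\cap v^\perp$, depending only on $\Omega$ and $v$, such that $\theta(w)$ has positive degree on every curve [BM14], [BLMNPS21, Theorem 21.25].

If $\Pi$ is rational in (d), we may take $w$ integral. Then $\theta(w)$ is nef, and it is big because $w^2>0$. It is semiample by the base-point-free theorem, and hence ample.

### 2.2 Moving the central charge

Let $\mathcal A$ be the pullback of a complete family to a smooth connected quasi-projective variety $B$. Let $0\in B$, and suppose that $N:=N(\mathcal A_0)$ extends to a constant lattice of $(1,1)$-classes over $B$.

For $E\in\mathcal A_b$, let $\bar v(E)\in N^\vee$ be the orthogonal projection of its Mukai vector. This is locally constant in families. It is a numerical invariant, because the Mukai condition implies that $N(\mathcal A_b)$ is generated by classes of stable objects.

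The complement of $N$ in $N(\mathcal A_b)$ is negative definite. So if $E$ is stable, then $\bar v(E)^2\ge v(E)^2\ge-2$. We set
$$R:=\{u\in N^\vee\setminus0: u^2\ge-2\},\qquad \mathcal P_1:=\mathcal P(\mathcal A_0)\setminus\bigcup_{u\in R}u^\perp .$$
For any stability condition on $\mathcal A_b$ with central charge in $N_{\mathbb C}$, stable objects have $\bar v(E)\in R$.

**Lemma 2.1.** *The hyperplanes $u^\perp$, for $u\in R$, are locally finite in $\mathcal P(\mathcal A_0)$. For each $\Omega\in\mathcal P(\mathcal A_0)$ there is a constant $C$ such that $\|u\|\le C|Z(u)|$ for all $u\in R$ with $Z(u)\ne0$. It can be chosen uniformly on compact subsets of $\mathcal P_1$.*

*Proof.* We argue as in [Bri08, §8]. The quantity $|Z(u)|$ is comparable to $|u_+|$, and for $u\in R$ we have $|u_-|^2\le|u_+|^2+2$. This gives the estimate when $|u_+|\ge1$. It also shows that, as $\Omega$ ranges over a compact set, only finitely many $u\in R$ ever have $|u_+|\le1$. All three claims follow. ∎

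**Lemma 2.2.** *Let $\sigma\in\mathrm{Stab}^\dagger(\mathcal A_0)$ with $\eta(\sigma)\in\mathcal P_1$. Then $\sigma$ extends to a stability condition over $B$ with respect to $N^\vee$, and its fibres satisfy $\sigma_b\in\mathrm{Stab}^\dagger(\mathcal A_b)$.*

*Proof.* The stability condition of Definition 1.1 is also one with respect to $N^\vee$. The support property holds by Lemma 2.1, and boundedness holds because a class in $N^\vee$ determines a class in $T^\vee$.

Join its fibre at $0$ to $\sigma$ by a path in $\mathrm{Stab}^\dagger(\mathcal A_0)$. The hyperplanes have real codimension two, so we may assume that the central charge lies in $\mathcal P_1$ for all $t>0$. By (a), an initial segment lifts to stability conditions over $B$. The rest lifts in finitely many steps, since the constant in Lemma 2.1 is uniform along it. The fibre at $0$ of the endpoint is $\sigma$, by uniqueness of lifts.

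It remains to check that the central charges stay in $\mathcal P_0(\mathcal A_b)$. A $(-2)$-class of $N(\mathcal A_b)$ pairs non-trivially with $\Omega_T$, so its projection to $N^\vee$ is non-zero and lies in $R$. It therefore pairs non-trivially with every element of $\mathcal P_1$. ∎

### 2.3 Test classes

We now show that finitely many objects suffice to recognize a stability condition with a given central charge.

Let $\Omega\in\mathcal P_1$ be normalized. Choose $C\ge1$ such that $|u_-|\le C|Z(u)|$ for all $u\in R$, both for $\Omega$ and for all nearby normalized vectors. We call distinct primitive vectors $v_1,\dots,v_k\in N$ *test classes* if:

- $\operatorname{Im}Z(v_j)>0$ and $|(v_j)_-|<|Z(v_j)|/(3C)$ for all $j$;
- the set of all numbers $\frac1\pi\arg Z(v_j)+m$, with $m\in\mathbb Z$, has all its gaps shorter than $1/6$.

Test classes exist because rational rays are dense in $N_{\mathbb R}$. They have positive square, and remain test classes after a small change of $\Omega$.

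**Lemma 2.3.** *Let $\tau$ and $\tau'$ be stability conditions on $\mathcal A_b$ with central charge $Z$. Suppose that for each $j$, some object $U_j$ of class $v_j$ is stable for both, with the same phase. Then $\tau=\tau'$.*

*Proof.* Let $E$ be $\tau'$-semistable of phase $\phi$, and let $\psi$ be the smallest phase of its $\tau$-Harder–Narasimhan factors. There is a triangle $E_1\to E\to G$ in which $G$ is $\tau$-stable of phase $\psi$, and all $\tau$-phases of $E_1$ are at least $\psi$.

Choose a shift $U$ of some $U_j$ with phase $\vartheta\in[\psi+\frac23,\psi+\frac56]$. Then
$$\chi(G,U)=-(\bar v(G),v(U))\ \ge\ |Z(G)|\,|Z(U)|\left(-\cos\pi(\vartheta-\psi)-\tfrac13\right)>0 .$$
Comparing phases gives $\mathrm{Hom}^i(G,U)=0$ for $i<0$, and also for $i\ge2$ by Serre duality. So $\mathrm{Hom}(G,U)\ne0$.

We have $\mathrm{Hom}(E_1[1],U)=0$ because $\vartheta<\psi+1$, so $\mathrm{Hom}(E,U)\neq0$. As $E$ and $U$ are both $\tau'$-semistable, it follows that $\phi\le\vartheta\le\psi+\frac56$.

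Thus objects with $\tau'$-phases at least $\phi$ have $\tau$-phases at least $\phi-\frac56$. The same holds with $\tau$ and $\tau'$ exchanged, and taking right orthogonals gives the corresponding upper bounds. The two slicings are therefore at distance less than $1$. Since the central charges agree, $\tau=\tau'$ by [Bri07, Lemma 6.4]. ∎

### 2.4 The isotropic case

The next statement assembles known results on twisted K3 surfaces. We use the identification of the K-theoretic Mukai lattice of $D^b(Y,\alpha)$ with the twisted Hodge structure of [HS05]; see [Mou19, Hot22].

**Proposition 2.4.** *The existence part of Theorem B holds if $A$ is isotropic.*

*Proof.* Choose a primitive isotropic $e\in N(A)$. Move $\sigma$ and $\sigma'$ so that they are generic for $e$ and $\varphi(e)$ respectively. Then $Y:=M_\sigma(e)$ is a K3 surface.

Its twisted universal family gives a functor $D^b(Y,\alpha)\to A$. This is fully faithful by the Bondal–Orlov criterion. It is an equivalence, because a Calabi–Yau category with $HH^0=\mathbb C$ has no non-trivial semiorthogonal decomposition. The same applies to $A'$. So we may assume that $A=D^b(Y,\alpha)$ and $A'=D^b(Y',\alpha')$, that $\varphi$ preserves the point class $e$, and that on each surface all skyscraper sheaves are stable of a common phase.

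By [Bri08, §10], and [HMS08, §3.1] in the twisted case, such a stability condition is determined up to even shift by its central charge. Moreover, the $GL_2^+(\mathbb R)$-orbit of $\Omega$ contains a unique vector with $\Omega^2=0$ and $(\Omega,e)=-1$, and the imaginary part of that vector projects to an ample class in $(e^\perp/e)_{\mathbb R}=H^2(Y,\mathbb R)$.

So $\varphi$ induces a Hodge isometry $H^2(Y,\mathbb Z)\to H^2(Y',\mathbb Z)$ taking an ample class to an ample class. By the classical Torelli theorem we may identify $Y$ with $Y'$ so that this isometry is the identity. Then $\varphi=\exp(\gamma)$ for some $\gamma\in H^2(Y,\mathbb Z)$.

Let $\beta$ and $\beta'$ be B-field lifts of $\alpha$ and $\alpha'$. Since $\varphi$ preserves the Hodge structures, $\beta'-\beta-\gamma$ has zero $(0,2)$-part. Hence $\alpha=\alpha'$ in the Brauer group, and tensoring with a twisted line bundle gives an equivalence $A\to A'$. Its action differs from $\varphi$ by a Hodge isometry $\exp(c)$ with $c$ integral, and necessarily $c\in\mathrm{Pic}(Y)$.

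Correcting by this line bundle gives $P$ with $P_*=\varphi$. Skyscraper sheaves are stable for both $P\sigma$ and $\sigma'$, so these agree after composing $P$ with an even shift. ∎

## 3 Universal families

Let $A$ be complete and $\sigma\in\mathrm{Stab}^\dagger(A)$. Let $M$ be a non-empty finite disjoint union of moduli spaces $M_\sigma(v_j)$ of objects with phases in $(0,1]$. We assume that each $v_j$ is primitive of positive square, and that $\sigma$ is $v_j$-generic.

A twisted universal family $\mathcal U=(E_x)_{x\in M}$ defines a functor
$$\Psi:D^b(M,\alpha)\to A,\qquad\Psi(\mathcal O_x)=E_x .$$
Its right adjoint is $\Psi^R(E)=\mathcal Hom(\mathcal U,E)\otimes\omega_M^\bullet$, where $\omega_M^\bullet$ is the dualizing complex. The monad $\mathbb T:=\Psi^R\Psi$ has kernel $F\otimes p_2^*\omega_M^\bullet$, where
$$F:=\mathcal Hom(p_2^*\mathcal U,p_1^*\mathcal U).$$
The derived fibre of $F$ at $(x,y)$ is $\mathrm{Hom}^\bullet(E_y,E_x)$. All the $E_x$ lie in a single heart, so by Serre duality $F$ has Tor-amplitude in $[0,2]$.

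### 3.1 Split-generation

Fix an $\alpha$-twisted vector bundle $V$ of positive rank, and set $\Psi_V:=\Psi(V\otimes-):D^b(M)\to A$.

**Lemma 3.1.** *The map $(\Psi_V)_*:K_0^{top}(M)_{\mathbb Q}\to\widetilde H(A)_{\mathbb Q}$ is surjective, and the counit $\varepsilon:\Psi\Psi^R\to\mathrm{id}_A$ has a section $s$.*

*Proof.* On a component $M_\sigma(v)$, the class $(\Psi_V^R)_*w$ has rank $-\mathrm{rk}(V)\,(v,w)$. If $w\perp v$, its first Chern class is $\pm\mathrm{rk}(V)\,\theta(w)$. So $(\Psi_V^R)_*$ is injective by the Mukai condition. Its adjoint $(\Psi_V)_*$ with respect to the Euler forms is therefore surjective.

This surjection is a morphism of Hodge structures, so $\Psi$ induces a surjection onto $HH_2(A)$. The map on Hochschild homology induced by a functor $\Psi:\mathcal C\to A$ of smooth proper categories is the composition
$$HH_\bullet(\mathcal C)\to HH_\bullet(\mathcal C,\Psi^R\Psi)\cong HH_\bullet(A,\Psi\Psi^R)\xrightarrow{\ \varepsilon\ }HH_\bullet(A);$$
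see [Pol14]. Since the Serre functor $S_A$ is $[2]$, we have
$$HH_2(A,K)\cong\mathrm{Hom}(S_A^{-1}[2],K)\cong\mathrm{Hom}(\mathrm{id}_A,K),$$
naturally in the endofunctor $K$. Hence composition with $\varepsilon$ maps $\mathrm{Hom}(\mathrm{id}_A,\Psi\Psi^R)$ onto $\mathrm{Hom}(\mathrm{id}_A,\mathrm{id}_A)$. ∎

In particular, each object $E$ of $A$ is a summand of $\Psi\Psi^RE$.

### 3.2 Reconstruction

The following is a form of Beck's theorem for separable monads; compare [Bal11, MM15]. We give the proof because we need it at the level of kernels.

**Lemma 3.2.** *Let $\Psi:\mathcal C\to A$ and $\Psi':\mathcal C\to A'$ be functors between smooth proper idempotent-complete categories, whose counits have sections. Suppose that $\kappa:\Psi^R\Psi\to\Psi'^R\Psi'$ is an isomorphism of kernels which respects the multiplications. Then there is an equivalence $P:A\to A'$ with $P\Psi\cong\Psi'$.*

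*Proof.* The isomorphism $\kappa$ also respects units, since two-sided units are unique. We use it to identify both monads with $\mathbb T$, and write $\mu$ for the multiplication. Both $\Psi$ and $\Psi'$ are then right $\mathbb T$-modules.

Let $L$ be a functor out of $\mathcal C$ with a right action $a:L\mathbb T\to L$. Consider the maps
$$d_0=a\Psi^R,\quad d_1=L\Psi^R\varepsilon\ :\ L\mathbb T\Psi^R\to L\Psi^R,\qquad t=L\Psi^Rs\ :\ L\Psi^R\to L\mathbb T\Psi^R .$$
Clearly $d_1t=1$. Naturality gives
$$td_0=(a\mathbb T\Psi^R)\circ(L\mathbb T\Psi^Rs),\qquad td_1=(L\mu\Psi^R)\circ(L\mathbb T\Psi^Rs).$$
Hence $d_0td_0=d_0td_1$, by associativity of the action. So $d_0t$ is idempotent, and its image is a split coequalizer of $d_0$ and $d_1$. The image exists because categories of kernels are idempotent-complete. We denote it by $L\otimes_{\mathbb T}\Psi^R$.

Split coequalizers are preserved by composition with any functor, on either side. Thus $(L\otimes_{\mathbb T}\Psi^R)\Psi$ is the coequalizer of $L\mathbb T\mathbb T\rightrightarrows L\mathbb T$, which is $L$ as a right module. For $L=\Psi$ we have $d_0t=s\varepsilon$, so $\Psi\otimes_{\mathbb T}\Psi^R\cong\mathrm{id}_A$. The same statements hold with $\Psi'$ in place of $\Psi$.

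Now set $P:=\Psi'\otimes_{\mathbb T}\Psi^R$ and $P':=\Psi\otimes_{\mathbb T}\Psi'^R$. Then $P\Psi\cong\Psi'$ and $P'\Psi'\cong\Psi$ as right modules, so
$$P'P\cong(P'\Psi')\otimes_{\mathbb T}\Psi^R\cong\Psi\otimes_{\mathbb T}\Psi^R\cong\mathrm{id}_A .$$
By symmetry $PP'\cong\mathrm{id}_{A'}$. ∎

### 3.3 Uniqueness

**Proposition 3.3.** *Let $A$ be complete. If an autoequivalence $\Phi$ acts trivially on $\widetilde H(A)$ and fixes some $\sigma\in\mathrm{Stab}^\dagger(A)$, then $\Phi\cong\mathrm{id}_A$. Hence the uniqueness part of Theorem B holds.*

*Proof.* Choose a primitive $v$ with $v^2>0$, and move $\sigma$ so that it is $v$-generic. Changing the sign of $v$ if necessary, take $M=M_\sigma(v)$ as above.

The autoequivalence $\Phi$ induces an automorphism of $M$. By naturality of $\theta$, this acts trivially on $H^2(M,\mathbb Z)$. It is therefore the identity, by [Bea83, Proposition 10] and [HT13, Theorem 2.1]. So $\Phi\mathcal U\cong\mathcal U\otimes L$ for a line bundle $L$.

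The class $(\Psi_V^R)_*v$ has non-zero rank, and is unchanged by tensoring with $L$ because $\Phi_*v=v$. Thus $c_1(L)=0$, and $L$ is trivial since $M$ is simply connected. Fix an isomorphism $\rho:\Psi\to\Phi\Psi$.

By Lemma 3.1, each power $\Phi^m$ is a summand of $\Phi^m\Psi\Psi^R\cong\Psi\Psi^R$. Each is indecomposable, since $HH^0(A)=\mathbb C$. By the Krull–Schmidt theorem, $\Phi^m\cong\mathrm{id}_A$ for some $m>0$.

The rule $f\mapsto\rho^{-1}\Phi(f)\rho$ defines an automorphism $c$ of $F$. Its $m$th power is conjugation by an automorphism of $\mathcal U$. Such an automorphism is a constant scalar, so $c^m=1$. Therefore $F=\bigoplus_\zeta F_\zeta$ splits into eigenobjects.

On the fibre $\mathrm{Ext}^\bullet(E_x,E_x)$ over a point of the diagonal, $c$ is an algebra automorphism. It is the identity on $\mathrm{Ext}^1(E_x,E_x)\cong T_xM$, because $\rho$ is an isomorphism of families and so respects Kodaira–Spencer maps. The algebra is generated in degree one, so $c$ is the identity on it.

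Thus for $\zeta\ne1$, the complex $F_\zeta$ vanishes near the diagonal. The complement of the diagonal is connected, and on it $F$ is a shifted twisted vector bundle. So $F_\zeta=0$ everywhere, and $c=1$.

Since $\mathrm{Hom}(\Psi G,\Psi G')\cong\mathrm{Hom}(G,\mathbb TG')$, this means that $\Phi(f)\rho_G=\rho_{G'}f$ for every morphism $f:\Psi G\to\Psi G'$ in $A$. Define
$$\nu:=(\Phi\varepsilon)\circ(\rho\Psi^R)\circ s:\ \mathrm{id}_A\to\Phi .$$
Taking $f=\varepsilon_{\Psi G}$ gives $\nu_{\Psi G}=\rho_G\,\varepsilon_{\Psi G}\,s_{\Psi G}=\rho_G$. So $\nu$ is an isomorphism on the image of $\Psi$. It is then an isomorphism by Lemma 3.1. ∎

## 4 Deformations

Let $A$ and $A'$ be fibres of complete families over $S$ and $S'$, and let $\varphi$ be a Hodge isometry between their Mukai lattices. Until §4.5 we assume that $A$ is not isotropic. The lattice $N:=N(A)$ has signature $(2,r-2)$, where $r$ is its rank. By Meyer's theorem, $r\le4$.

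### 4.1 A common base

**Lemma 4.1.** *There is a smooth connected affine variety $B$ of dimension $22-r\ge18$, with a point $0$ and maps to $S$ and $S'$, such that the pulled-back families $\mathcal A$ and $\mathcal A'$ satisfy:*

- *$\mathcal A_0=A$ and $\mathcal A'_0=A'$;*
- *$N$ extends to a constant lattice of $(1,1)$-classes, and $\varphi$ to an isomorphism of variations of Hodge structure;*
- *the period map from $B$ to the period domain $D_N$ of $N^\perp$ is a local isomorphism at $0$.*

*Proof.* Use $\varphi$ to identify the two Mukai lattices, and let $p$ and $p'$ be the local period maps. Since $N$ contains both polarizing lattices, $D_N$ is a submanifold of both period domains. By the period condition,
$$\{(s,s'):p(s)=p'(s')\in D_N\}$$
is a manifold which submerses onto $D_N$.

This manifold is a germ of the locus of Hodge classes for the tuple consisting of $\varphi$ and a basis of $N$. That locus is algebraic by [CDK95], and the tuple is tautologically a flat section over it. Take $B$ to be a general slice of dimension $\dim D_N=22-r$ through the given point. ∎

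To *shrink* $B$ will mean to replace it by a connected affine étale neighbourhood with a single point over $0$. We write $B^\circ:=B\setminus\{0\}$.

### 4.2 Versality

The kernel of an equivalence $P:\mathcal A_b\to\mathcal A'_b$ is a perfect complex on $\mathcal X_b\times\mathcal X'_b$. It satisfies $\mathrm{Ext}^\bullet(P,P)\cong HH^\bullet(\mathcal A'_b)$, so it is simple and has no negative self-extensions. Complexes with these two properties form a $\mathbb G_m$-gerbe over an algebraic space locally of finite type over $B$ [Lie06].

On this space, it is an open condition to be the kernel of a functor $\mathcal A_b\to\mathcal A'_b$, since such kernels form a $B$-linear semiorthogonal component. It is then an open condition to be an equivalence, and an open and closed condition to induce $\varphi$. Let $\mathrm{Eq}$ be the resulting open subspace.

**Proposition 4.2.** *The map $\mathrm{Eq}\to B$ is étale.*

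*Proof.* It is unramified because $\mathrm{Ext}^1(P,P)\cong HH^1(\mathcal A'_b)=0$.

For smoothness we use Pridham's theorem [Pri24]: if the Chern character of a perfect complex in a smooth projective family remains of Hodge type, then every obstruction to extending the complex lies in the kernel of the semiregularity map. Here the Chern character of $P$ does remain of Hodge type. Indeed, the associated correspondence is the composite of the projection to $\widetilde H(\mathcal A_b)$, the map $\varphi$, and the inclusion of $\widetilde H(\mathcal A'_b)$, and each is a morphism of variations of Hodge structure. So it suffices to show that the semiregularity map is injective.

Under the Hochschild–Kostant–Rosenberg isomorphism, the semiregularity map is the trace map $\mathrm{Ext}^2(P,P)\to HH_{-2}(\mathcal X_b\times\mathcal X'_b)$ [BF08]. It takes values in the direct summand
$$HH_\bullet\big(\mathrm{Fun}(\mathcal A_b,\mathcal A'_b)\big)\cong\mathrm{Hom}\big(HH_\bullet(\mathcal A_b),HH_\bullet(\mathcal A'_b)\big).$$
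The trace map is linear over $HH^\bullet(\mathcal A'_b)$, and sends the identity of $P$ to $P_*$. So it sends $\xi\in HH^2(\mathcal A'_b)\cong\mathrm{Ext}^2(P,P)$ to the map $\xi\cap P_*(-)$.

Now $P_*$ is an isomorphism, and $HH_\bullet(\mathcal A'_b)$ is a free $HH^\bullet(\mathcal A'_b)$-module of rank one by the Calabi–Yau property. So this map vanishes only if $\xi=0$. ∎

### 4.3 The equivalence over the punctured base

The next lemma is a variant of the standard density argument for Noether–Lefschetz loci; compare [Ogu03].

**Lemma 4.3.** *Every non-constant holomorphic disc in $B$ centred at $0$ contains a point $b$ such that $\mathcal A_b$ is isotropic.*

*Proof.* Let $\omega(t)$ be a holomorphic generator of $H^{2,0}$ along the disc. The line it spans is non-constant, and orthogonal to $T$.

There is a real class $x\in T^\perp$, of type $(1,1)$ at $t=0$, such that $(x,\omega(t))$ is not identically zero. Otherwise $\omega(t)$ would be an isotropic vector in the span of $\omega(0)$ and $\overline{\omega(0)}$, and its line would be constant.

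We have $x^2<0$, so we may choose $y\in T_{\mathbb R}$ such that $e_0:=x+y$ is isotropic. The function $(e_0,\omega(t))$ has an isolated zero at $t=0$. The Mukai lattice contains a hyperbolic plane, so rational vectors are dense in its real isotropic cone. For a rational isotropic $e$ close to $e_0$, the function $(e,\omega(t))$ has a zero by Rouché's theorem. ∎

Now let $\sigma$ and $\sigma'$ be as in Theorem B. Move them so that $\Omega=\eta(\sigma)$ is normalized and lies in $\mathcal P_1$, and choose test classes $v_1,\dots,v_k$. After a further small move we may assume that $\Pi$ is rational, that $\sigma$ is generic for each $v_j$, and that $\sigma'$ is generic for each $\varphi(v_j)$.

Extend $\sigma$ and $\sigma'$ over $B$ by Lemma 2.2. By §2.1(b), after shrinking $B$ there are no strictly semistable objects in these classes. By §2.1(b) and (c), we obtain smooth proper relative moduli spaces
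$$M:=\bigsqcup_jM_\sigma(v_j)\to B,\qquad M':=\bigsqcup_jM_{\sigma'}(\varphi v_j)\to B$$
of objects with phases in $(0,1]$.

**Proposition 4.4.** *After shrinking $B$, there is a $B^\circ$-linear equivalence $P^\circ:\mathcal A|_{B^\circ}\to\mathcal A'|_{B^\circ}$ which induces $\varphi$ and takes $\sigma_b$ to $\sigma'_b$ for every $b\in B^\circ$.*

*Proof.* Let $I\subset\mathrm{Eq}$ be the locus of equivalences which take every object of $M_b$ to an object of $M'_b$. It is open, because stability is open and $M$ is proper over $B$. By Lemma 2.3, its closed points are exactly those $P\in \mathrm{Eq}$ with $P\sigma_b=\sigma'_b$.

The map $I\to B$ is étale by Proposition 4.2, and injective on closed points by Proposition 3.3. So it is an open immersion. Its image contains every $b$ with $\mathcal A_b$ isotropic, by Proposition 2.4. By Lemma 4.3, the complement of the image has no positive-dimensional component through $0$. After shrinking, the image therefore contains $B^\circ$.

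The obstruction to a universal kernel over $B^\circ$ is a class in $H^2(B^\circ,\mathbb G_m)$. It extends to $B$ by purity [Gro68], so it vanishes after shrinking once more. ∎

### 4.4 Specialization

**Lemma 4.5.** *After shrinking $B$, we may identify $M$ with $M'$, together with their gerbes, so that the universal families satisfy $P^\circ\mathcal U\cong\mathcal U'$ over $B^\circ$.*

*Proof.* The equivalence $P^\circ$ identifies the two moduli stacks over $B^\circ$. Let $f$ be the induced isomorphism of coarse spaces over $B^\circ$. We extend it one component at a time.

Let $w\in N\cap v_j^\perp$ be the class of §2.1(d). Write it as an integral combination of classes of stable objects of $A$. After shrinking, these objects extend over $B$ by §2.1(c). Taking determinants of their morphism complexes with $\mathcal U$ gives a line bundle $L$ on $M_\sigma(v_j)$ with fibrewise class $\theta(w)$; it is untwisted because $w\perp v_j$. It is ample on the fibre at $0$, so we may assume that it is relatively ample. In the same way, $\varphi(w)$ gives a relatively ample line bundle $L'$ on $M_{\sigma'}(\varphi v_j)$.

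Since $P^\circ$ induces $\varphi$, the bundles $L$ and $f^*L'$ have the same first Chern class on each fibre. The fibres are simply connected, so the two bundles differ by a line bundle pulled back from $B^\circ$. That bundle extends to $B$, and we may assume it is trivial.

The fibres over $0$ have codimension at least two, so sections of powers of $L$ and $L'$ extend across them. Hence $f$ identifies the two section rings. Taking Proj extends $f$ to an isomorphism over $B$.

Finally, the isomorphism of gerbes over $B^\circ$ is given by an invertible sheaf twisted by their difference. This extends to a reflexive twisted sheaf of rank one on $M$, which is invertible because $M$ is smooth. ∎

We now have $B$-linear functors $\Psi:D^b(M,\alpha)\to\mathcal A$ and $\Psi':D^b(M,\alpha)\to\mathcal A'$, with $P^\circ\Psi\cong\Psi'$ over $B^\circ$. Let $\mathbb T$ and $\mathbb T'$ be their monads, with multiplications $\mu$ and $\mu'$. Let $F$ and $F'$ be the complexes on $M\times_BM$ defined as in §3. Over $B^\circ$, the equivalence $P^\circ$ gives an isomorphism $\kappa^\circ:\mathbb T\to\mathbb T'$ which respects the multiplications.

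**Proposition 4.6.** *The isomorphism $\kappa^\circ$ extends to an isomorphism $\kappa:\mathbb T\to\mathbb T'$ over $B$ which respects the multiplications.*

*Proof.* Let $W$ be a variety smooth over $B$, with fibre $W_0$ over $0$. Let $K$ be a perfect complex on $W$ with Tor-amplitude in $[-4,\infty)$. The fibre $W_0$ has codimension at least $18$, so the local cohomology of a vector bundle along it vanishes in degrees below $18$. Hence $H^i_{W_0}(W,K)=0$ for $i<14$. In particular, restriction gives an isomorphism
$$H^0(W,K)\xrightarrow{\ \sim\ }H^0(W\setminus W_0,K).\tag{4.1}$$

We apply this twice. First,
$$\mathrm{Hom}(\mathbb T,\mathbb T')=H^0\big(M\times_BM,\ F^\vee\otimes F'\big),$$
and the complex on the right is untwisted with Tor-amplitude in $[-2,2]$. So $\kappa^\circ$ extends uniquely to a morphism $\kappa$. The same applies to its inverse. The two extensions are mutually inverse, by (4.1) for the endomorphisms of $\mathbb T$ and of $\mathbb T'$.

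Second, the kernel of $\mathbb T\mathbb T$ is
$$p_{13*}\big(F_{12}\otimes F_{23}\otimes p_2^*\omega^\bullet_{M/B}\otimes p_3^*\omega^\bullet_{M/B}\big),$$
where $F_{ij}$ denotes the pullback of $F$ to $M\times_BM\times_BM$. By Grothendieck duality for $p_{13}$, the dualizing complexes cancel and
$$\mathrm{Hom}(\mathbb T\mathbb T,\mathbb T')=H^0\big(M\times_BM\times_BM,\ F_{12}^\vee\otimes F_{23}^\vee\otimes F'_{13}\big).$$
This identification commutes with restriction to $B^\circ$, and the complex on the right is untwisted with Tor-amplitude in $[-4,2]$. The element $\kappa\circ\mu-\mu'\circ(\kappa\kappa)$ vanishes over $B^\circ$. So it vanishes, by (4.1). ∎

### 4.5 Proofs of the main results

*Proof of Theorem B.* Uniqueness is Proposition 3.3, and existence in the isotropic case is Proposition 2.4. Suppose that $A$ is not isotropic.

The adjunctions defining $\mathbb T$ and $\mathbb T'$ commute with base change. So Proposition 4.6 gives a multiplicative isomorphism $\Psi_0^R\Psi_0\cong\Psi_0'^R\Psi'_0$ on the fibre at $0$. Both counits have sections, by Lemma 3.1. Lemma 3.2 now gives an equivalence $P:A\to A'$ with $P\Psi_0\cong\Psi'_0$.

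To identify $P_*$, choose a twisted vector bundle $V$ of positive rank on the smooth quasi-projective variety $M$. The maps $\varphi\circ(\Psi_V)_*$ and $(\Psi'_V)_*$ are morphisms of local systems on $B$. They agree over $B^\circ$, hence also at $0$. Thus $\varphi$ and $P_*$ agree on the image of $(\Psi_V)_*$. By Lemma 3.1, $P_*=\varphi$.

Therefore $P\sigma$ and $\sigma'$ have the same central charge. The objects of $M'_0$ are stable for both, with the same phases. So $P\sigma=\sigma'$ by Lemma 2.3. ∎

*Proof of Theorem C.* Suppose that $\varphi$ preserves orientation, and choose $\sigma\in\mathrm{Stab}^\dagger(A)$. Then $\varphi(\eta(\sigma))$ lies in $\mathcal P_0^+(A')$, so it has a lift $\sigma'\in\mathrm{Stab}^\dagger(A')$. Theorem B provides an equivalence inducing $\varphi$.

Conversely, suppose that $\varphi$ is induced by an equivalence. If $A$ is isotropic, the proof of Proposition 2.4 identifies both categories with twisted K3 surfaces, in such a way that $\mathcal P^+$ is the component determined by an ample class. Every equivalence between twisted K3 surfaces preserves this orientation [HMS09, Rei19].

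If $A$ is not isotropic, the image of $\mathrm{Eq}\to B$ is an open neighbourhood of $0$ by Proposition 4.2. It contains an isotropic point $b$ by Lemma 4.3, so $\varphi$ preserves orientation at $b$. This says that orthogonal projection between the positive planes of $\varphi(\Omega_T)$ and $\Omega_{T'}$ preserves orientation. That condition is independent of $b$, so it holds at $0$. ∎

*Proof of Corollary D.* An equivalence induces a Hodge isometry. Conversely, both categories are complete by §1.2, and in each case $T$ contains a vector $\lambda$ with $\lambda^2=2$. The reflection $x\mapsto x-(x,\lambda)\lambda$ is an orientation-reversing Hodge isometry, as observed for cubics in [Huy17]. So any Hodge isometry can be corrected to preserve orientation, and Theorem C applies. ∎

*Proof of Corollary E.* Apply Theorem B with $A'=A$. Taking $\varphi=\mathrm{id}$ shows that the kernel of $\mathrm{Aut}^\dagger(A)\to O^+(A)$ acts freely and transitively on the fibres of $\eta$. So the covering is Galois, with this kernel as its deck group. The equivalences constructed in the proof of Theorem C preserve $\mathrm{Stab}^\dagger(A)$, which gives surjectivity. Taking $\sigma'=\sigma$ gives the last statement. ∎
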